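\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\heading}[2]{\bigskip\noindent (#1) {\sc #2}.\par\nobreak\bigskip}
\newcommand{\step}[2]{\medskip{\it Step #1}. {\sc #2.}\par\nobreak\smallskip}
\newcommand{\proofof}[1]{\medskip{\it Proof of }{\bf #1}.\par\nobreak\smallskip}
\newcommand{\done}{\hfill$\square$\par}

\begin{document}
\title[Almost all local algebras are factors of type III$_1$]
{Almost all local algebras\\ are factors of type III$_1$}
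\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a Haag--Kastler net with positive energy and a unique vacuum, acting
on a separable Hilbert space, the vacuum state is shown to have trivial
centralizer in the algebra of the double cone of radius $r$ for almost
every $r$. This algebra is therefore a factor of type III$_1$, unless it
reduces to the scalars. No assumption on short distances, phase space,
duality or pointlike fields is made, and examples show that exceptional
radii can occur. The method applies also to thermal states. In addition,
the formula for the generator of a half-sided modular inclusion is
extended, as a sharp inequality, to inclusions of local algebras.
\end{abstract}
\maketitle

\section{Introduction}

R. V. Kadison (\cite{Ka}) and M. Guenin and B. Misra (\cite{G-M}) began
in 1963 to study what the principles of quantum field theory imply for
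the von Neumann algebra of a bounded space-time region. Two questions
have remained from that period: whether this algebra is a factor, and
what its type is. For the free field, H. Araki (\cite{Ar1}, \cite{Ar2})
found factors of type III. In the general case, H. J. Borchers
(\cite{Bo1}) proved that a non-zero local projection is equivalent to
the identity in the algebra of any slightly larger region.

For wedges both questions are settled. Lightlike translations map a
wedge into itself and have a positive generator, and this leads to a
factor of type III$_1$ (W. Driessler \cite{Dr1}, R. Longo \cite{Lo1}).
The abstract form of this situation is the half-sided modular inclusion
of H.-W. Wiesbrock (\cite{Wie}), whose structure and type were analysed
by Borchers (\cite{Bo2}, \cite{Bo4}) and by H. Araki and L. Zsid\'o
(\cite{A-Z}).

No non-zero translation maps a bounded region into itself, and the
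general results for such regions rest on additional hypotheses.
Driessler (\cite{Dr2}) obtained type III from dilation invariance.
Conformal invariance reduces double cones to wedges (\cite{B-G-L}).
K. Fredenhagen (\cite{Fr1}) obtained type III$_1$ from asymptotic scale
invariance, and D. Buchholz and R. Verch (\cite{B-V}) from a non-trivial
scaling limit. Adding a phase space condition, Buchholz, C. D'Antoni and
Fredenhagen (\cite{B-D-F}) identified a local algebra with the tensor
product of the hyperfinite III$_1$ factor and its own center. The center
is left undetermined by these short distance arguments. See \cite{Y} for
a survey and \cite{Re}, Section 5.3, for a recent account.

We show that the basic axioms alone answer both questions for almost all
regions. For all $r$ outside a set which is both Lebesgue null and
meager, the algebra of the double cone of radius $r$ is trivial or a
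factor of type III$_1$ (Theorem \ref{local}). The same is true for the
$r$-neighbourhood of any bounded set, and it is true without exception
for spacelike cones. The qualification ``almost all'' cannot be removed:
we construct a Poincar\'e covariant net whose double cone algebras have
non-trivial center for a dense set of radii of Hausdorff dimension one
(Proposition \ref{examples}).

The idea is to treat the radius as a further coordinate. The union of
the sets $O_r\times\{r\}$, where $O_r$ is the double cone of radius $r$,
is mapped into itself when $r$ is increased by $a>0$ and the time is
shifted by $a$ or by $-a$. Thus the family of all double cones admits
two half-sided translations, although none of its members admits one.
Neither generator is positive, but their difference is twice the energy,
and this suffices. The proof is short, and it works with the KMS
condition in place of the spectrum condition.

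We also extend the basic identity of the half-sided theory,
$\log\Delta_N-\log\Delta_M=2\pi P$. If $N$ stays inside $M$ under
translations by less than $\delta$ in either direction, then
$\log\Delta_N-\log\Delta_M\geq\pi\delta P$, and $\pi$ is the best
constant (Theorem \ref{ineq}).

\section{Main Results}

\heading{a}{Notations and facts from modular theory}

Throughout, $H$ is a separable Hilbert space, with scalar product
$(\,\cdot\,|\,\cdot\,)$ linear in the first variable, $\Omega\in H$ is a
unit vector, and $\omega=(\,\cdot\;\Omega\,|\,\Omega)$. For a von
Neumann algebra $M$ on $H$ we put
\begin{align*}
M^\omega&=\{x\in M\,;\ \omega(xy)=\omega(yx)\text{ for all }y\in M\},\\
L(M)&=\overline{\{x\,\Omega\,;\ x=x^*\in M\}} .
\end{align*}
The \emph{centralizer} $M^\omega$ is a $*$-algebra containing the center
of $M$. We call $\omega$ \emph{ergodic} on $M$ if it is faithful on $M$
and $M^\omega=\C1$.

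For a closed real linear subspace $L\subset H$ let
\[
L'=\{\eta\in H\,;\ (\xi\,|\,\eta)\in\R\text{ for all }\xi\in L\}.
\]
This is the orthogonal complement of $iL$ for the real scalar product
$\Re(\,\cdot\,|\,\cdot\,)$. For selfadjoint $x,y$ we have
$(y\Omega\,|\,x\Omega)=\omega(xy)=\overline{\omega(yx)}$, so
\begin{equation}\label{centr}
x=x^*\in M^\omega\quad\Longrightarrow\quad x\,\Omega\in L(M)\cap L(M)' .
\end{equation}

When $\Omega$ is cyclic and separating for $M$, we write $\Delta_M$ and
$J_M$ for the modular operator and conjugation. Let
$\mathbb S=\{z\in\C\,;\ 0<\Im z<1/2\}$. We use three known facts.

\begin{itemize}
\item[(F1)] $J_MMJ_M=M'$ and $J_M\Delta_M^{it}=\Delta_M^{it}J_M$. The
domain of $\Delta_M^{1/2}$ is $L(M)+iL(M)$, and
$\Delta_M^{1/2}\xi=J_M\xi$ for $\xi\in L(M)$. In particular $L(M)$
determines $\Delta_M$ and $J_M$ (see \cite{A-Z}, Section 2(a) and
Lemma 2.9).
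\item[(F2)] If $\omega$ is ergodic on $M$ and $M\neq\C1$, then $M$ is a
factor of type III$_1$ (\cite{Lo1}, proof of Theorem 3; see also
\cite{M-V}, Lemma 2.1).
\item[(F3)] Let $\Omega$ be cyclic and separating for $N$ and $M$, and
let $X$ be a contraction with $X\,L(N)\subset L(M)$. Then
$X(s)=\Delta_M^{-is}X\Delta_N^{is}$, $s\in\R$, extends to a strongly
continuous family of contractions on $\overline{\mathbb S}$, analytic in
$\mathbb S$, with $X(s+\frac i2)=J_MX(s)J_N$ (\cite{A-Z}, Theorem 2.12,
with the sign of the variable reversed).
\end{itemize}

A subset of $\R$ will be called \emph{negligible} if it is contained in
a countable union of compact Lebesgue null sets. The complement of a
negligible set contains a dense $G_\delta$ of full measure.

\heading{b}{The Ergodicity Theorem}

\begin{theorem}\label{erg}
{\rm (Ergodicity Theorem)}
Let $U(t)=e^{itP}$ be a strongly continuous unitary group on $H$ which
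fixes $\Omega$. Let $I\subset\R$ be an open interval and $(M_r)_{r\in I}$
a family of von Neumann algebras on $H$, each having $\Omega$ as a
separating vector, such that
\begin{equation}\label{speed}
U(t)\,M_r\,U(t)^*\subset M_s\,,\qquad r,s\in I,\quad |t|<s-r .
\end{equation}
Assume one of the following two conditions:
\begin{itemize}
\item[(G)] $P\geq0$;
\item[(T)] all $M_r$ are contained in a von Neumann algebra $M$ for
which $\Omega$ is cyclic and separating and $\Delta_M=e^{-\beta P}$ with
some $\beta>0$.
\end{itemize}
Then, for every $r\in I$ outside a negligible set:
\begin{itemize}
\item[(1)] every element of $M_r^{\,\omega}$ commutes with all $U(t)$;
\item[(2)] if the only elements of $M_r$ commuting with all $U(t)$ are
the scalars, in particular if $\ker P=\C\,\Omega$, then $\omega$ is
ergodic on $M_r$, and $M_r$ is either $\C1$ or a factor of type
{\rm III}$_1$;
\item[(3)] $M_r$ is generated by the algebras $M_s$ with $s<r$.
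\end{itemize}
\end{theorem}

\noindent{\bf Remark.} Conditions (G) and (T) say that $\omega$ is a
ground state, respectively a KMS state. If $P\geq0$ and
$U(t)M_0U(t)^*\subset M_0$ for $t\geq0$, then $M_r=U(r)^*M_0U(r)$
satisfies (\ref{speed}). These algebras are conjugate by unitaries fixing
$\Omega$, so no $r$ is exceptional, and (1) reduces to the known
statement for half-sided translations (\cite{Wie}, \cite{Bo4}, and the
state case of \cite{A-Z}, Theorem 2.2(4)). In general the $M_r$ need not
even be isomorphic.

\medskip
\noindent{\bf Outline of the proof.} We choose measurably a vector
$\xi(r)\in L(M_r)\cap L(M_r)'$ and regard $\xi$ as an element of
$L^2(\R,H)$. Shifts in $r$ and the group $U$ act on this space, so $\xi$
has a spectral measure $\mu$ on $\R^2$. By (\ref{speed}), the Fourier
transform of $\mu$ is real on the two diagonals. Under (G) or (T) this
forces $\mu$ to be concentrated at zero energy. The last step is akin to
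the classical argument that a quantum field cannot be an operator at a
single point (\cite{Wig}).

\heading{c}{Local algebras}

We write the points of Minkowski space $\R^d$, $d\geq2$, as $(t,\bx)$,
and put $e_0=(1,\mathbf 0)$ and $O_r=\{(t,\bx)\,;\ |t|+|\bx|<r\}$. A
\emph{double cone of radius} $r$ is a Poincar\'e transform of $O_r$. A
\emph{vacuum net} assigns to each double cone $O$ a von Neumann algebra
$\A(O)$ on the separable Hilbert space $H\neq\C\,\Omega$, subject to the
following axioms.
\begin{itemize}
\item[(A1)] $\A(O)\subset\A(\widetilde O)$ if $O\subset\widetilde O$.
\item[(A2)] $\A(O)$ and $\A(\widetilde O)$ commute if $O$ and
$\widetilde O$ are spacelike separated.
\item[(A3)] $U(x)\A(O)U(x)^*=\A(O+x)$, where $U$ is a strongly continuous
unitary representation of $\R^d$ with spectrum in the closed forward
light cone.
\item[(A4)] The $U$-invariant vectors are the multiples of $\Omega$, and
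$\Omega$ is cyclic for $\bigcup_O\A(O)$.
\end{itemize}
For an open set $G$, the algebra $\A(G)$ is the one generated by all
$\A(O)$ with $O\subset G$. The net is \emph{split} if there is a type I
factor between $\A(O)$ and $\A(\widetilde O)$ whenever $\widetilde O$
contains the closure of $O$. A \emph{spacelike cone} is a translate of
$\bigcup_{\lambda>0}\lambda O$, where the double cone $O$ is spacelike to
the origin.

\begin{theorem}\label{local}
{\rm (Structure of local algebras)}
Let $\A$ be a vacuum net.
\begin{itemize}
\item[(1)] Let $G$ be a double cone, or any bounded convex open set,
containing the origin. For every $r>0$ outside a negligible set,
$\omega$ is ergodic on $\A(rG)$, and $\A(rG)$ is either $\C1$ or a factor
of type {\rm III}$_1$.
\item[(2)] The same holds with $rG$ replaced by the open Euclidean
$r$-neighbourhood of an arbitrary non-empty bounded set.
\item[(3)] If $\A$ is split and $G$ is a double cone containing the
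origin, then for every $r>0$ outside a negligible set $\A(rG)$ is either
$\C1$ or the hyperfinite factor of type {\rm III}$_1$.
\item[(4)] For every spacelike cone $S$, $\omega$ is ergodic on $\A(S)$,
and $\A(S)$ is a factor of type {\rm III}$_1$.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks.} The alternative $\C1$ does not occur for large
$r$. It does not occur at all if the net is weakly additive, that is, if
the translates of each $\A(O)$ generate $\A(\R^d)$.

In a Poincar\'e covariant net a single negligible set of radii serves for
all double cones. In a dilation covariant net the exceptional set in (1)
is empty.

A normal representation of a factor is faithful. So the conclusions on
center and type hold in every locally normal representation of the net,
charged or thermal.

The split property follows from energy nuclearity (\cite{B-D-F}). By (3),
nuclearity therefore determines almost all double cone algebras up to
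isomorphism. Compared with \cite{B-D-F}, the short distance hypothesis
and the center both disappear, at the cost of a negligible set of radii.

\heading{d}{Time bands}

Case (T) of Theorem \ref{erg} applies to a KMS state on any stationary
space-time, with $M_r$ the algebra of a region swept out during the time
interval $(-r,r)$. It also has a form which involves no space-time.

\begin{theorem}\label{band}
Let $M$ be a von Neumann algebra with separable predual, $\varphi$ a
faithful normal state on $M$ with modular group $\sigma^\varphi$, and
$A\subset M$ any von Neumann subalgebra. Let $A_r$ be generated by the
algebras $\sigma_t^\varphi(A)$ with $|t|<r$. Then, for every $r>0$
outside a negligible set, the centralizer of $\varphi|_{A_r}$ equals
$A_r\cap M^\varphi$. If $M^\varphi=\C1$ and $A\neq\C1$, then for these
$r$ the algebra $A_r$ is a factor of type {\rm III}$_1$.
\end{theorem}

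Since $A_r$ need not be invariant under $\sigma^\varphi$, its modular
group is in general not a restriction of $\sigma^\varphi$. Algebras of
this kind appear in holography as time band algebras (\cite{L-L},
\cite{G-L}).

\heading{e}{Exceptional radii}

We call a non-empty compact set $C\subset(0,\infty)$ \emph{thin} if
$\dist(\,\cdot\,,C)^{-\theta}$ is locally integrable for some $\theta>0$.
Every such compact set of upper box dimension less than one is thin.

\begin{proposition}\label{examples}
{\rm (1)} Let $d\geq2$ and let $E$ be a countable union of thin sets.
There is a Poincar\'e covariant vacuum net on $\R^d$ such that $\A(O_r)$
has non-trivial center for every $r\in E$. This net has a mass gap,
$\Omega$ is cyclic for every $\A(O_r)$, and every $\A(O_r)$ is generated
by the algebras $\A(O_s)$ with $s<r$.

{\rm (2)} There is a Poincar\'e covariant vacuum net on $\R^4$ such that
$\A(O_1)$ is a factor of type {\rm I}$_\infty$.
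\end{proposition}

Taking for $E$ a union of self-similar Cantor sets, we obtain an
exceptional set which has Hausdorff dimension one in every subinterval of
$(0,\infty)$.

These examples are not additive: their double cone algebras are not
generated by the algebras of arbitrarily small subregions. We have not
been able to decide whether an additive Poincar\'e covariant net, for
instance one generated by Wightman fields, can have an exceptional
radius.

\heading{f}{A modular inequality}

For a selfadjoint operator $X$ and $\xi\in\Dom|X|^{1/2}$ we write
$\langle X\rangle_\xi$ for the value of the quadratic form of $X$ at
$\xi$. For $X\geq0$ and $\xi$ outside this domain we put
$\langle X\rangle_\xi=\infty$. Araki's relative entropy of two normal
states on $M$ is denoted by $S_M(\,\cdot\,\|\,\cdot\,)$.

\begin{theorem}\label{ineq}
{\rm (Modular Inequality)}
Let $N\subset M$ be von Neumann algebras with common cyclic and
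separating vector $\Omega$. Let $U(t)=e^{itP}$ fix $\Omega$, with
$P\geq0$, and assume that for some $\delta>0$
\[
U(t)\,N\,U(t)^*\subset M\,,\qquad |t|<\delta .
\]
\begin{itemize}
\item[(1)] The unitaries
$T(s)=\Delta_M^{-is}\,U(-\delta\tanh\pi s)\,\Delta_N^{is}$, $s\in\R$,
extend to a weakly continuous family of contractions on
$\overline{\mathbb S}\setminus\{\frac i2\}$ which is analytic in
$\mathbb S$.
\item[(2)] Every
$\xi\in\Dom|\log\Delta_N|^{1/2}\cap\Dom|\log\Delta_M|^{1/2}$ belongs to
$\Dom P^{1/2}$, and
\begin{equation}\label{main.ineq}
\langle\log\Delta_N\rangle_\xi-\langle\log\Delta_M\rangle_\xi\ \geq\
\pi\delta\,\langle P\rangle_\xi .
\end{equation}
The constant $\pi$ cannot be increased.
\item[(3)] For every unitary $u\in N$ and $\omega_u=\omega(u^*\cdot u)$,
\[
S_M(\omega_u\|\omega)\ \geq\ S_N(\omega_u\|\omega)
+\pi\delta\,\langle P\rangle_{u\Omega} .
\]
\end{itemize}
\end{theorem}

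\noindent{\bf Remarks.} Inequality (\ref{main.ineq}) is not used in the
proof of Theorem \ref{erg}, but it helps to explain case (G). The
operator $-\log\Delta_{M_r}$ grows with $r$ at a rate at least $\pi P$,
so one expects an eigenvalue whose eigenvector carries energy not to stay
at zero.

Upper bounds for $-\log\Delta_{\A(O)}$ by the energy are due to Buchholz,
D'Antoni and Longo (\cite{B-D-L1}, \cite{B-D-L2}), and Longo (\cite{Lo2})
derived a Bekenstein bound from them. Statement (3) is a bound in the
opposite direction. Consider a vacuum net satisfying wedge duality, in
which $\Omega$ is cyclic for $\A(O_r)$. For $R>r$ and a unitary
$u\in\A(O_r)$, the two results together give
\[
\pi(R-r)\,\langle P\rangle_{u\Omega}\ \leq\
S_{\A(O_R)}(\omega_u\|\omega)\ \leq\ 2\pi R\,\langle P\rangle_{u\Omega}.
\]

\heading{g}{Plan of the proofs}

The proofs are arranged as follows:
\begin{itemize}
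\item[--] Section 3 treats Theorem \ref{erg},
\item[--] Section 4 treats Theorems \ref{local} and \ref{band},
\item[--] Section 5 treats Proposition \ref{examples},
\item[--] Section 6 treats Theorem \ref{ineq}.
\end{itemize}

\section{The Ergodicity Theorem}

We begin with a lemma on measures in the plane, whose points we write as
$(k,p)$.

\begin{lemma}\label{measure}
Let $\mu$ be a finite positive Borel measure on $\R^2$ such that
\[
\widehat\mu(a,t)=\int e^{i(ak+tp)}\,d\mu(k,p)
\]
is real whenever $|t|=|a|$. Assume either that $\mu(\{p<0\})=0$, or that
the image of $\mu$ under $(k,p)\mapsto(-k,-p)$ is $e^{-\beta p}\mu$ for
some $\beta>0$. Then $\mu(\{p\neq0\})=0$.
\end{lemma}

{\it Proof.} The images of $\mu$ under the two maps $(k,p)\mapsto k\pm p$
have the real Fourier transforms $a\mapsto\widehat\mu(a,\pm a)$. Hence
they are symmetric measures on $\R$, and
$\int\arctan(k\pm p)\,d\mu=0$. So the bounded function
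\[
g(k,p)=\arctan(k+p)-\arctan(k-p)
\]
satisfies $\int g\,d\mu=0$. This function is positive for $p>0$, zero for
$p=0$ and negative for $p<0$. Under the first assumption the claim
follows at once.

Under the second assumption, $g(-k,-p)=-g(k,p)$ gives
$\int g\,e^{-\beta p}\,d\mu=-\int g\,d\mu=0$. Therefore
$\int g\,(1-e^{-\beta p})\,d\mu=0$, and here the integrand is
non-negative and is strictly positive for $p\neq0$.
\done

\proofof{Theorem \ref{erg}}

Put $L_r=L(M_r)$ and $Z_r=L_r\cap L_r'$. Let $Q$ be the orthogonal
projection onto $(\ker P)^\perp$. Since $U(t)\Omega=\Omega$, condition
(\ref{speed}) gives
\begin{equation}\label{speedL}
U(t)\,L_r\subset L_s\,,\qquad r,s\in I,\quad |t|<s-r .
\end{equation}

\step{1}{Dependence of $Z_r$ on $r$}

Let $e_r$, $e_r'$ and $q_r$ be the orthogonal projections of the real
Hilbert space $(H,\Re(\,\cdot\,|\,\cdot\,))$ onto $L_r$, $L_r'$ and
$Z_r$. Fix a dense sequence $(\eta_j)$ in $H$.

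By (\ref{speedL}) the family $(e_r)$ is increasing, so
$\|(e_s-e_r)\eta_j\|^2=\|e_s\eta_j\|^2-\|e_r\eta_j\|^2$ for $r<s$. Each
monotone function $r\mapsto\|e_r\eta_j\|^2$ has at most countably many
discontinuities. Hence there is a countable set $D\subset I$ such that
$r\mapsto e_r$ is strongly continuous at every point of $I\setminus D$.
The same holds for $e_r'=1+i\,e_r\,i$.

The positive contraction $e_re_r'e_r$ has $Z_r$ as its space of fixed
vectors. By the spectral theorem,
\begin{equation}\label{alternating}
(e_re_r'e_r)^n\ \text{ decreases strongly to }\ q_r\quad
\text{as }n\to\infty .
\end{equation}
It follows that, for every $\eta\in H$, the map $r\mapsto q_r\eta$ is
Borel, and that
\begin{equation}\label{usc}
r\mapsto\|q_r\eta\|^2\ \text{ is upper semicontinuous at every point of }
I\setminus D .
\end{equation}

\step{2}{The spectral measure of a section}

Fix $\eta\in H$ and a compact interval $I_0\subset I$. Define
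$\xi\in L^2(\R,H)$ by $\xi(r)=q_r\eta$ for $r\in I_0$ and $\xi(r)=0$
otherwise. The formula
\[
\big(V(a,t)\zeta\big)(r)=U(t)\,\zeta(r-a)
\]
defines a strongly continuous unitary representation of $\R^2$ on
$L^2(\R,H)$. Let $\mu$ be the spectral measure of $\xi$ for $V$, so that
\begin{equation}\label{muhat}
\widehat\mu(a,t)=\int_\R\big(U(t)\,\xi(r-a)\,\big|\,\xi(r)\big)\,dr .
\end{equation}
The variable $p$ corresponds to the operator $P$ acting pointwise in $r$.
Thus
\begin{equation}\label{mass}
\mu(\{p\neq0\})=\int_{I_0}\|Q\,q_r\eta\|^2\,dr .
\end{equation}

Let $|t|<a$. The integrand in (\ref{muhat}) vanishes unless $r-a$ and $r$
both lie in $I_0$. In that case $U(t)\xi(r-a)\in U(t)L_{r-a}\subset L_r$
by (\ref{speedL}), while $\xi(r)\in L_r'$, so the integrand is real.
Hence $\widehat\mu(a,t)$ is real for $|t|<a$. By continuity and the
relation $\widehat\mu(-a,-t)=\overline{\widehat\mu(a,t)}$, it is real for
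all $|t|\leq|a|$.

\step{3}{Use of {\rm (G)} or {\rm (T)}}

Under (G) we have $\mu(\{p<0\})=0$.

Under (T), $U(t)=\Delta_M^{-it/\beta}$ commutes with $J_M$. All values of
$\xi$ lie in $L(M)$, so $e^{-\beta P/2}\xi(r)=J_M\xi(r)$ by (F1). In
particular the measure $e^{-\beta p}\mu$ is finite, and
\begin{align*}
\int e^{i(ak+tp)}e^{-\beta p}\,d\mu(k,p)
&=\int_\R\big(U(t)J_M\,\xi(r-a)\,\big|\,J_M\,\xi(r)\big)\,dr\\
&=\overline{\widehat\mu(a,t)}=\widehat\mu(-a,-t).
\end{align*}
So the image of $\mu$ under $(k,p)\mapsto(-k,-p)$ is $e^{-\beta p}\mu$.

In both cases Lemma \ref{measure} applies. By (\ref{mass}),
$Qq_r\eta=0$ for almost every $r\in I_0$. We let $\eta$ run through the
sequence $(\eta_j)$ and exhaust $I$ by countably many intervals $I_0$.
This shows that
\[
E_0=\{r\in I\,;\ Q\,q_r\neq0\}
\]
is a Lebesgue null set.

\step{4}{The set $E_0\cup D$ is negligible}

Taking adjoints in the real Hilbert space, $Qq_r\neq0$ if and only if
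$q_rQ\neq0$. So $E_0$ is the union of the countably many sets
\[
E_{j,m}=\{r\in I\,;\ \|q_rQ\eta_j\|\geq1/m\},\qquad j,m\geq1 .
\]
By (\ref{usc}) the closure of $E_{j,m}$ in $I$ is contained in
$E_{j,m}\cup D$, and is therefore null. A relatively closed subset of $I$
is a countable union of compact sets. Hence $E_0\cup D$ is negligible.

\step{5}{Conclusion}

Let $r\in I\setminus(E_0\cup D)$, so that $Z_r\subset\ker P$.

If $x=x^*\in M_r^{\,\omega}$, then $x\Omega\in\ker P$ by (\ref{centr}).
Choose $s\in I$ with $s>r$. For $|t|<s-r$ the operator $U(t)xU(t)^*-x$
belongs to $M_s$ and annihilates $\Omega$, so it is zero. By the group
law $x$ commutes with all $U(t)$. Since $M_r^{\,\omega}$ is spanned by
its selfadjoint elements, (1) follows.

Statement (2) follows from (1) and (F2). Note here that if
$\ker P=\C\,\Omega$ and $x\in M_r$ commutes with all $U(t)$, then
$x\Omega\in\C\,\Omega$, so $x$ is a scalar.

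For (3), let $N\subset M_r$ be generated by the $M_s$ with $s<r$. As
$r\notin D$, we have $L(N)=L_r$. We restrict both algebras to the
subspace $\overline{N\Omega}=\overline{M_r\Omega}$. The restriction is
faithful, and $\Omega$ becomes cyclic and separating for both. By (F1)
they have the same modular conjugation $J$. Then
$N'=JNJ\subset JM_rJ=M_r'$, and so $N=M_r$.
\done

\section{Local Algebras and Time Bands}

\proofof{Theorem \ref{local}}

The generator $P$ of $t\mapsto U(te_0)$ is positive. The origin is the
only point of the closed forward light cone with zero energy, so
$\ker P=\C\,\Omega$ by (A3) and (A4).

We recall the standard argument for the following fact.
\begin{itemize}
\item[$(*)$] If every bounded set has a translate which is spacelike to
the open set $G$, then $\Omega$ is separating for $\A(G)$.
\end{itemize}
Let $a\in\A(G)$ with $a\Omega=0$, and let $b\in\A(O)$ for some double
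cone $O$. For all $x$ in a non-empty open set, $O+x$ is spacelike to $G$,
and then $a\,U(x)b\Omega=U(x)bU(x)^*a\Omega=0$. By (A3), the function
$x\mapsto a\,U(x)b\Omega$ is the continuous boundary value of a function
analytic in the forward tube, so it vanishes identically. Thus
$ab\Omega=0$, and $a=0$ by (A4). In particular $(*)$ applies to all
bounded open sets.

(1) Choose $c>0$ such that $ct\,e_0\in G$ for $|t|<1$. By convexity,
\[
rG+ct\,e_0\subset rG+(s-r)G=sG\,,\qquad |t|<s-r .
\]
So Theorem \ref{erg} applies, with condition (G), to $M_r=\A(rG)$,
$r>0$, and to the group $t\mapsto U(ct\,e_0)$.

(2) If $G_r$ denotes the $r$-neighbourhood, then $G_r+te_0\subset G_s$
for $|t|<s-r$, and Theorem \ref{erg} applies to $M_r=\A(G_r)$.

(3) Let $r$ lie outside the negligible set which Theorem \ref{erg}
provides in (1), and let $r_n$ increase strictly to $r$. Choose type I
factors $F_n$ with $\A(r_nG)\subset F_n\subset\A(r_{n+1}G)$. By Theorem
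\ref{erg}(3), the increasing sequence $(F_n)$ generates $\A(rG)$, which
is therefore hyperfinite. There is only one hyperfinite factor of type
III$_1$ with separable predual (\cite{Haa}).

(4) Write $S=x_0+\Gamma$, where $\Gamma$ is an open convex cone of
spacelike vectors. Since $\Gamma+\Gamma\subset\Gamma$, the cone
$x_0-\Gamma$ is spacelike to $S$. Both cones contain a translate of every
bounded set. Hence $\Omega$ is separating for $\A(S)$ by $(*)$, and
$\A(S)\neq\C1$ by (A4).

Choose $v\in\Gamma$ so long that $v+te_0\in\Gamma$ for $|t|<1$, and put
$M_r=\A(S-rv)$ for $r\in\R$. For $|t|<s-r$ we have
$(s-r)v+te_0\in\Gamma$, hence $S-rv+te_0\subset S-sv$. By Theorem
\ref{erg}, $\omega$ is ergodic on $M_r$ for at least one $r$. The unitary
$U(rv)$ fixes $\Omega$ and carries $M_r$ onto $\A(S)$. So $\omega$ is
ergodic on $\A(S)$, and (F2) applies.
\done

\proofof{Theorem \ref{band}}

In the GNS representation of $\varphi$, put $P=-\log\Delta_M$. The family
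$(A_r)_{r>0}$ satisfies (\ref{speed}), and (T) holds with $\beta=1$. An
element of $M$ commutes with all $e^{itP}$ exactly when it lies in
$M^\varphi$. By Theorem \ref{erg}(1), the centralizer of $\varphi|_{A_r}$
is contained in $A_r\cap M^\varphi$ for $r$ outside a negligible set. The
opposite inclusion holds by definition. The last statement follows from
(F2).
\done

\section{Exceptional Radii}

\proofof{Proposition \ref{examples}(1)}

We use a generalized free field, viewed in the familiar way as a free
field with one further space coordinate $z$ (cf.\ \cite{D-R}). The medium
will be very dense near the hyperplanes $z=2r$, $r\in E$. The
fluctuations there are then so small that the field at a fixed time can
be restricted to these hyperplanes, and the restriction gives a central
element.

\step{1}{The medium}

Write $E=\bigcup_nC_n$, where $C_n$ is thin with exponent $\theta_n$. Let
$\rho_n(z)=\dist(z,2C_n)^{-\theta_n}$ where this distance is less than
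one, and $\rho_n(z)=0$ elsewhere. Choose $c_n>0$ so small that
\[
\rho=1+\sum_nc_n\rho_n\quad\text{satisfies}\quad\rho-1\in L^1(\R).
\]
Let $K=L^2(\R,\rho\,dz)$. Since $H^1(\R)\subset L^\infty(\R)$, the form
$\int(|w'|^2+\rho|w|^2)\,dz$ defines an equivalent norm on the Sobolev
space $H^1(\R)$. So it is closed and densely defined in $K$. Let $B\geq1$
be the selfadjoint operator in $K$ with
\[
\Dom B=H^1(\R),\qquad\|Bw\|^2=\int\big(|w'|^2+\rho\,|w|^2\big)\,dz .
\]
It commutes with complex conjugation. For $\bp\in\R^{d-1}$ put
$\varepsilon_\bp=(B^2+|\bp|^2)^{1/2}$.

We claim that propagation in $z$ has speed at most one: if the real
function $u\in C_c^\infty(\R)$ vanishes on $[b,\infty)$, then
\begin{equation}\label{propagation}
w_t=\varepsilon_\bp^{-1}\sin(t\varepsilon_\bp)\,u\quad
\text{vanishes on }[\,b+|t|,\infty).
\end{equation}
Since $u\in\Dom B$, the map $t\mapsto w_t$ is $C^1$ with values in
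$H^1(\R)$ and $C^2$ with values in $K$. The functions $w_t$ are real, and
with $\kappa^2=1+|\bp|^2$,
\[
\int\big(\rho\,\ddot w_t\,v+w_t'\,v'+\kappa^2\rho\,w_t\,v\big)\,dz=0,
\qquad v\in H^1(\R).
\]
Let $\chi$ be a smooth non-decreasing function, bounded together with its
derivative, which is zero on $(-\infty,b]$ and positive on $(b,\infty)$.
Put
\[
\mathcal E(t)=\int\chi(z-t)\,
\big(\rho\,\dot w_t^2+\kappa^2\rho\,w_t^2+(w_t')^2\big)\,dz .
\]
Taking $v=\chi(\,\cdot-t)\,\dot w_t$ and using $\rho\geq1$, we get
\[
\dot{\mathcal E}(t)=-\int\chi'(z-t)\,\big(\rho\,\dot w_t^2
+\kappa^2\rho\,w_t^2+(w_t')^2+2\,w_t'\,\dot w_t\big)\,dz\leq0 .
\]
As $\mathcal E(0)=0$, we have $\mathcal E(t)=0$ for $t\geq0$. Together
with $w_{-t}=-w_t$ this proves (\ref{propagation}).

\step{2}{The regions}

In $\R^d\times\R$ put
\[
\widehat O_r=\{(t,\bx,z)\,;\ |t|+|\bx|<r,\ \ |t|+|z|<2r\}.
\]
For a double cone $O=gO_r$, with $g$ a proper orthochronous Poincar\'e
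transformation, let $\widehat O=(g\times\mathrm{id})\widehat O_r$. This
is well defined, because the stabilizer of $O_r$ consists of rotations.

The map $O\mapsto\widehat O$ preserves inclusions. By covariance it is
enough to consider an inclusion $gO_r\subset O_R$, where $g$ is a pure
boost of rapidity $\vartheta\geq0$ followed by a translation with time
component $t_0$. The tips of $gO_r$ lie in the closure of $O_R$, which is
the ball of radius $R$ for the norm $|t|+|\bx|$. The difference of the
tips has norm $2re^\vartheta$, and their time components are
$t_0\pm r\cosh\vartheta$. Hence $re^\vartheta\leq R$ and $|t_0|\leq R-r$.
For $(t,\bx)\in O_r$, the time component $t'$ of $g(t,\bx)$ therefore
satisfies
\[
|t'-t|\leq|t_0|+r(\cosh\vartheta-1)+r\sinh\vartheta\leq2(R-r).
\]
So $|t|+|z|<2r$ implies $|t'|+|z|<2R$, as required.

\step{3}{The net}

Let $\mathfrak h=L^2(\R^{d-1},K)$. For real $F\in C_c^\infty(\R^d)$ and
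real $u\in C_c^\infty(\R)$ define $[F,u]\in\mathfrak h$ by
\[
[F,u](\bp)=\varepsilon_\bp^{-1/2}\int_\R\widetilde F(t,\bp)\,
e^{it\varepsilon_\bp}u\;dt ,
\]
where the tilde denotes the Fourier transform in $\bx$. Diagonalizing $B$
exhibits $\mathfrak h$ as a direct integral of one-particle spaces of
free scalar fields, with masses $m$ in the spectrum of $B$. So
$\mathfrak h$ carries a positive energy representation $U_1$ of the
Poincar\'e group, with masses $\geq1$, such that
$U_1(g)[F,u]=[F\circ g^{-1},u]$. The scalar product
$([F_1,u_1]\,|\,[F_2,u_2])$ is the integral of the free two-point
function of mass $m$, evaluated at $F_1$ and $F_2$, against the spectral
measure of $B$ between $u_1$ and $u_2$. This measure is real. Hence the
scalar product is real if the supports of $F_1$ and $F_2$ are spacelike
separated.

Let $\mathfrak L(O)$ be the closed real linear span of the vectors
$[F,u]$ with $\supp F\times\supp u\subset\widehat O$. On the symmetric
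Fock space $H$ over $\mathfrak h$, let $\A(O)$ be generated by the Weyl
operators $W(\zeta)$, $\zeta\in\mathfrak L(O)$. Recall that $W(\zeta)$
depends strongly continuously on $\zeta$, that it is not a scalar for
$\zeta\neq0$, and that $W(\zeta_1)$ commutes with $W(\zeta_2)$ if
$(\zeta_1|\zeta_2)\in\R$. With Step 2 and the second quantization of
$U_1$ we obtain (A1)--(A3), Poincar\'e covariance, the uniqueness of the
vacuum and the mass gap. Every compact subset of $\widehat O_r$ lies in
some $\widehat O_s$ with $s<r$, so the algebras $\A(O_s)$, $s<r$,
generate $\A(O_r)$.

To see that $\Omega$ is cyclic for $\A(O_r)$, it suffices to show that
the complex span of $\mathfrak L(O_r)$ is dense (\cite{Ar1}). Let $\zeta$
be orthogonal to this span. If $\supp u\subset(-r,r)$, then
$([F,u]\,|\,\zeta)=0$ for all $F$ supported in $O_r$. By analyticity of
the translations the same holds for all $F$. Thus, for almost every
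$\bp$, the vector $\zeta(\bp)$ is orthogonal to the smallest subspace
$K_0\subset K$ which reduces $B$ and contains $C_c^\infty(-r,r)$. Now
$B^2=1-\rho^{-1}d^2/dz^2$ is a Sturm--Liouville operator. Its
Weyl--Titchmarsh representation (\cite{Wei}) sends $u$ to the function
$\lambda\mapsto\big(\int u\,y_{j,\lambda}\,\rho\,dz\big)_{j=1,2}$, where
$y_{1,\lambda},y_{2,\lambda}$ is a fundamental system of the eigenvalue
equation. These two solutions are linearly independent on $(-r,r)$, so
the transforms of a countable dense family in $C_c^\infty(-r,r)$ span
$\C^2$ at every $\lambda$. Hence $K_0=K$ and $\zeta=0$. This also
completes the verification of (A4).

\step{4}{The central elements}

Let $r\in C_n$, and consider integers $j\geq1$ with $2^{-j}<2r$. Put
\[
I_j=(2r-2^{-j},2r),\qquad m_j=\int_{I_j}\rho\,dz,\qquad
u_j=m_j^{-1}\,1_{I_j}\in K .
\]
On $I_j$ we have $\rho\geq c_n2^{j\theta_n}$, so
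\begin{equation}\label{ujnorm}
\|u_j\|^2=m_j^{-1}\leq c_n^{-1}\,2^{j(1-\theta_n)} .
\end{equation}
For $w\in H^1(\R)$ the number $(w|u_j)$ is a weighted mean of $w$ over
$I_j$, so
\begin{equation}\label{mean}
|(w|u_j)-w(2r)|\leq\int_{I_j}|w'|\,dz\leq2^{-j/2}\,\|Bw\| .
\end{equation}
Let $v_j=u_{j+1}-u_j$. Then $\|B^{-1}v_j\|\leq2\cdot2^{-j/2}$ by
(\ref{mean}), and with (\ref{ujnorm}) we get
\[
\|B^{-1/2}v_j\|^2\leq\|B^{-1}v_j\|\,\|v_j\|
\leq\mathrm{const}\cdot2^{-j\theta_n/2} .
\]
Hence $B^{-1/2}u_j$ converges to some $v\in K$. By (\ref{mean}),
$(B^{1/2}w\,|\,v)=w(2r)$ for all $w\in H^1(\R)$, so $v\neq0$.

Choose a real non-zero $h\in C_c^\infty(\R^{d-1})$ supported in
$\{|\bx|<r\}$, and define $\zeta_j,\zeta\in\mathfrak h$ by
\[
\zeta_j(\bp)=\widetilde h(\bp)\,\varepsilon_\bp^{-1/2}u_j\,,\qquad
\zeta(\bp)=\widetilde h(\bp)\,(B\varepsilon_\bp^{-1})^{1/2}v .
\]
The operators $(B\varepsilon_\bp^{-1})^{1/2}$ are injective contractions,
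so $\zeta_j\to\zeta$ and $\zeta\neq0$.

For real $u\in C_c^\infty(I_j)$, the vector
$\bp\mapsto\widetilde h(\bp)\varepsilon_\bp^{-1/2}u$ is the limit of
$[f\otimes h,u]$ as $f\in C_c^\infty(\R)$ runs through an approximate
identity with shrinking supports. So it belongs to $\mathfrak L(O_r)$.
Approximating $u_j$ in $K$ by such functions $u$, we get
$\zeta_j\in\mathfrak L(O_r)$, and hence $\zeta\in\mathfrak L(O_r)$.

Finally let $\supp F\times\supp u\subset\widehat O_r$. Since $F$, $h$,
$u$ and $u_j$ are real and $\varepsilon_{-\bp}=\varepsilon_\bp$,
\[
\Im\big([F,u]\,\big|\,\zeta_j\big)=\iint\widetilde F(t,\bp)\,
\overline{\widetilde h(\bp)}\,
\big(\varepsilon_\bp^{-1}\sin(t\varepsilon_\bp)u\,\big|\,u_j\big)
\,dt\,d\bp .
\]
The maximum of $|t|+|z|$ on $\supp F\times\supp u$ is less than $2r$. By
(\ref{propagation}) the integrand vanishes identically for large $j$.
Thus $([F,u]\,|\,\zeta)$ is real. We have shown that
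$0\neq\zeta\in\mathfrak L(O_r)\cap\mathfrak L(O_r)'$, so $W(\zeta)$ is a
non-scalar central element of $\A(O_r)$.
\done

\proofof{Proposition \ref{examples}(2)}

Let $\mathcal F$ be the net of the massive free scalar field on $\R^4$.
It is split (\cite{Bu}), and $\Omega$ is cyclic for
$\mathcal F(O_{1/2})$ and for its relative commutant in
$\mathcal F(O_1)$, and separating for $\mathcal F(O_1)$. By \cite{D-L}
there is a canonical type I factor $\mathcal N$ between
$\mathcal F(O_{1/2})$ and $\mathcal F(O_1)$. It is invariant under all
unitaries which preserve these two algebras and $\Omega$, in particular
under rotations. Define
\[
\A(gO_r)=
\begin{cases}
\C1,& r<1,\\
U(g)\,\mathcal N\,U(g)^*,& r=1,\\
\mathcal F(gO_r),& r>1 .
\end{cases}
\]
A proper inclusion of double cones strictly increases the radius, so (A1)
holds. The other axioms and Poincar\'e covariance are inherited from
$\mathcal F$.
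\done

\section{The Modular Inequality}

The proof of (1) follows Borchers' method of continuing in the modular
parameter and the translation parameter together (\cite{Bo2},
\cite{Bo3}), with Gaussian smoothing as in \cite{A-Z}, Section 6. The
use of a conformal map to exploit commutativity during a finite time
interval occurs in \cite{Fr2}.

\proofof{Theorem \ref{ineq}}

The function $z\mapsto\delta\tanh\pi z$ maps $\mathbb S$ conformally onto
the upper half-plane. It takes $\R$ onto $(-\delta,\delta)$, and
$s+\frac i2$ to $\delta\coth\pi s$. For $\Im\tau\geq0$ we write
$U(\tau)=e^{i\tau P}$. These operators are contractions, strongly
continuous in $\tau$ and analytic for $\Im\tau>0$.

\step{1}{Two analytic continuations}

Let $\xi,\eta\in H$ be unit vectors. For real $s$ and $w$ define
\begin{align*}
f_0(s,w)&=\big(\Delta_M^{-is}\,U(\delta\tanh\pi w)\,\Delta_N^{is}\,\xi
\,\big|\,\eta\big),\\
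f_1(s,w)&=\big(J_M\Delta_M^{-is}\,U(\delta\tanh\pi w)\,\Delta_N^{is}
J_N\,\xi\,\big|\,\eta\big),\\
f_2(s,w)&=\big(J_M\Delta_M^{-is}\,U(\delta\coth\pi w)\,\Delta_N^{is}
J_N\,\xi\,\big|\,\eta\big)\qquad(w\neq0).
\end{align*}
These functions are continuous and bounded by $1$.

For $|t|<\delta$ we have $U(t)L(N)\subset L(M)$. By (F3), for fixed $w$
the function $f_0(\,\cdot\,,w)$ has a bounded continuous extension to
$\overline{\mathbb S}$, analytic in $\mathbb S$, with value $f_1(s,w)$ at
$s+\frac i2$.

Since $J_M$ is antilinear, for fixed $s$ the function
\[
w\longmapsto\big(J_M\Delta_M^{-is}\,U(\delta\tanh\pi\overline w)\,
\Delta_N^{is}J_N\,\xi\,\big|\,\eta\big)
\]
is analytic and bounded in the strip $-\frac12<\Im w<0$. It is continuous
on the closed strip except at $-\frac i2$. For real $w$ its value at $w$
is $f_1(s,w)$, and its value at $w-\frac i2$ is $f_2(s,w)$.

\step{2}{Proof of {\rm (1)}}

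For $n\geq1$ and $j=0,1,2$ put
\[
f_{j,n}(z_1,z_2)=\frac n\pi\iint e^{-n(s-z_1)^2-n(w-z_2)^2}f_j(s,w)
\,ds\,dw .
\]
These are entire functions on $\C^2$. They are bounded when the imaginary
parts stay bounded, and they are bounded by $1$ on $\R^2$. By Step 1 we
may shift the line of integration in $s$, respectively in $w$; in the
second case we pass to the boundary line by dominated convergence. For
all $z_1,z_2\in\C$ this gives
\[
f_{0,n}\big(z_1+\tfrac i2,z_2\big)=f_{1,n}(z_1,z_2),\qquad
f_{1,n}\big(z_1,z_2-\tfrac i2\big)=f_{2,n}(z_1,z_2).
\]
The entire function $g_n(z)=f_{0,n}(z,-z)$ is therefore bounded on
$\overline{\mathbb S}$, and
\[
g_n(s)=f_{0,n}(s,-s),\qquad g_n\big(s+\tfrac i2\big)=f_{2,n}(s,-s),
\qquad s\in\R .
\]
By the three lines theorem $|g_n|\leq1$ on $\overline{\mathbb S}$.

As $n\to\infty$, these boundary values converge to $f_0(s,-s)$ and, for
$s\neq0$, to $f_2(s,-s)$. Each $g_n$ is the Poisson integral of its
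boundary values. Hence $g_n$ converges pointwise in $\mathbb S$ to the
Poisson integral $g$ of the limits. The function $g$ is analytic and
bounded by $1$. It extends continuously to
$\overline{\mathbb S}\setminus\{\frac i2\}$, with
$g(s)=f_0(s,-s)=(T(s)\xi\,|\,\eta)$ for real $s$. The construction is
sesquilinear in $\xi$ and $\eta$, so it defines the required contractions
$T(z)$.

\step{3}{A boundary formula}

Let $h$ be analytic and bounded by $1$ in the upper half-plane. Assume
that it extends continuously to $\R\setminus\{\pm\delta\}$ and that
$h(0)=1$. For $y>0$ put
\[
k_y(\tau)=\frac{y}{\pi\,\tau\,(\tau^2+y^2)}\,,
\]
so that $\tau k_y(\tau)$ is the Poisson kernel. We apply the residue
theorem to $(h-1)k_y$ in the upper half-plane. A small semicircle around
$0$ contributes nothing in the limit, since $h(0)=1$. The imaginary part
of the resulting identity is
\begin{equation}\label{pv}
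\mathrm{p.v.}\int_\R\Im h(\tau)\,k_y(\tau)\,d\tau
=\frac{1-\Re h(iy)}y\ \geq0 .
\end{equation}

\step{4}{Proof of {\rm (\ref{main.ineq})}}

Let $\xi$ be a unit vector as in (2), and let $\kappa$ denote the left
side of (\ref{main.ineq}). Formula (\ref{pv}) applies to the two
functions given by
\[
h(\delta\tanh\pi z)=(T(z)\xi\,|\,\xi),\qquad
h_0(\tau)=(U(\tau)\xi\,|\,\xi).
\]
The numbers $\mathcal E_y=(1-h_0(iy))/y$ are finite, and they increase to
$\langle P\rangle_\xi$ as $y\downarrow0$. Adding the two instances of
(\ref{pv}), we obtain
\begin{equation}\label{Ey}
\mathcal E_y\leq\mathrm{p.v.}\int_\R\Im\big(h(\tau)+h_0(\tau)\big)\,
k_y(\tau)\,d\tau .
\end{equation}
The region $|\tau|>\delta/2$ contributes $O(y)$ to this integral.

For $|\tau|\leq\delta/2$ write $\tau=\delta\tanh\pi s$ with $s$ real, and
put
\[
a=(\Delta_N^{is}-1)\xi,\quad b=(\Delta_M^{is}-1)\xi,\quad
\alpha(\tau)=\|a\|+\|b\|,\quad\gamma(\tau)=\|(U(\tau)-1)\xi\| .
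\]
Expanding $h(\tau)=\big(U(-\tau)(\xi+a)\,\big|\,\xi+b\big)$ gives
\begin{equation}\label{expand}
h(\tau)=\overline{h_0(\tau)}+(a|\xi)+(\xi|b)+R(\tau),\qquad
|R|\leq\alpha\gamma+\alpha^2 .
\end{equation}
The spectral measures of $\xi$ for $\log\Delta_N$ and $\log\Delta_M$ have
finite first absolute moments. So
$\tau^{-1}\Im\big((a|\xi)+(\xi|b)\big)$ is bounded and tends to
$\kappa/(\pi\delta)$ as $\tau\to0$. The contribution of this term to
(\ref{Ey}) therefore tends to $\kappa/(\pi\delta)$ as $y\downarrow0$.

It remains to estimate the contribution of $R$. The identity
$\int_\R|e^{is\lambda}-1|^2s^{-2}ds=2\pi|\lambda|$ and the finiteness of
the same moments show that $\alpha^2/\tau^2$ is integrable on
$[-\delta/2,\delta/2]$. By dominated convergence, both
\[
\int_{-\delta/2}^{\delta/2}\alpha^2\,|k_y|\,d\tau\qquad\text{and}\qquad
\epsilon_y=\int_{-\delta/2}^{\delta/2}\frac{\alpha^2}{\tau^2}\,
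\frac{y^2}{\tau^2+y^2}\,d\tau
\]
tend to $0$ as $y\downarrow0$. Since $\gamma^2=2-2\Re h_0$, the Poisson
formula gives $\int_\R\gamma^2(\tau^2+y^2)^{-1}d\tau=2\pi\mathcal E_y$.
By the Schwarz inequality,
\[
\int_{-\delta/2}^{\delta/2}\alpha\gamma\,|k_y|\,d\tau
\leq\frac1\pi\,\big(2\pi\,\epsilon_y\,\mathcal E_y\big)^{1/2}.
\]
Inserting (\ref{expand}) in (\ref{Ey}), we arrive at
\[
\mathcal E_y\leq\frac\kappa{\pi\delta}
+o(1)\,\big(1+\mathcal E_y^{1/2}\big),\qquad y\downarrow0 .
\]
Hence $\mathcal E_y$ stays bounded, and its limit $\langle P\rangle_\xi$
is at most $\kappa/(\pi\delta)$.

\step{5}{The constant}

Let $\A$ be a non-trivial M\"obius covariant local net on the line. Its
modular groups are geometric (\cite{B-G-L}). On the smooth vectors of the
M\"obius group this means that
\[
-\log\Delta_{\A(-r,r)}=\pi\,\big(rP-r^{-1}\widetilde P\,\big),
\]
where $\widetilde P\geq0$ generates the special conformal
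transformations. For $N=\A(-r,r)$, $M=\A(-r-\delta,r+\delta)$ and a
smooth vector $\xi$, the left side of (\ref{main.ineq}) equals
\[
\pi\delta\,\Big(\langle P\rangle_\xi
+\frac{\langle\widetilde P\rangle_\xi}{r(r+\delta)}\Big).
\]
Letting $r\to\infty$ shows that $\pi$ cannot be increased.

\step{6}{Proof of {\rm (3)}}

The vector $\xi=u\Omega$ lies in the domains of $\Delta_N^{1/2}$ and
$\Delta_M^{1/2}$. So the positive parts of $\log\Delta_N$ and
$\log\Delta_M$ have finite expectation in $\xi$. Moreover
$S_M(\omega_u\|\omega)$ is the expectation of $-\log\Delta_M$ in $\xi$,
possibly $+\infty$, and likewise for $N$ (see \cite{Lo2}, Section 2.3).
We may assume that $S_M(\omega_u\|\omega)<\infty$. By monotonicity of the
relative entropy, $S_N(\omega_u\|\omega)<\infty$ as well. Then $\xi$
satisfies the hypothesis of (2), and (\ref{main.ineq}) is the assertion.
\done

\end{document}
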